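\documentclass[reqno]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\e}{\eqref}
\newcommand{\ep}{\varepsilon}
\newcommand{\N}{\mathcal N}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\Re{\operatorname{Re}}

\begin{document}

\title[Absolute continuity on universal covers]{Absolute continuity of the
spectrum on universal covers of nearly hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Laplace--Beltrami operator, possibly with a periodic potential,
on the universal cover of a closed manifold of arbitrary dimension. Its whole
spectrum is shown to be absolutely continuous if the metric is close to a
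hyperbolic one and the potential is small. The integrated density of states is
then locally Lipschitz continuous.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be the universal cover of a closed Riemannian manifold, and let
$H=-\Delta+V$, where the potential $V$ is invariant under the deck group
$\Gamma$. The integrated density of states (IDS) of $H$ is the measure
\begin{equation}
\N(\Lambda)=\tr\bigl(1_F\,E(\Lambda)\,1_F\bigr),
\label{eq:IDS}\end{equation}
where $E(\cdot)$ is the spectral measure of $H$ and $1_F$ is the characteristic
function of a fundamental domain. Since $\N$ and $E$ have the same null sets,
the spectrum of $H$ is absolutely continuous (a.c.) exactly when $\N$ is. For
the Euclidean space, absolute continuity was established by L.~E.~Thomas
\cite{Th} by means of the Floquet theory. On general coverings eigenvalues may
occur \cite{KOS}.

For manifolds of negative curvature there is no Floquet theory. It is an old
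question, usually attributed to S.-T.~Yau, whether in this case the Laplacian on
$X$ is free of eigenvalues and, moreover, has a.c. spectrum; see \cite{DG, BMP}.
Criteria based on identities of Rellich type were found by F.~Xavier \cite{Xa}
and by H.~Donnelly and N.~Garofalo \cite{DG}. They require sign or decay
conditions which one cannot expect from a periodic metric. W.~Ballmann,
M.~Mukherjee and P.~Polymerakis \cite{BMP} proved absolute continuity for
homogeneous and for asymptotically harmonic Hadamard manifolds; if such a manifold
covers a closed negatively curved one, it is a symmetric space (see \cite{BCG}).
The local limit theorem of F.~Ledrappier and S.~Lim \cite{LL} holds for all
negatively curved metrics, but it concerns the bottom of the spectrum and does not
determine the spectral type. Without periodicity the answer is negative
\cite{Don}. Much more is known on trees; see \cite{ABS} for periodic and
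\cite{Kl, ASW} for weakly random potentials.

Our goal is to give a positive answer, in every dimension and at all energies,
for all metrics in a $C^3$-neighborhood of a metric of constant negative
curvature. A small periodic potential is also allowed, and no symmetry or
genericity is assumed. As far as we know, in dimensions higher than two absolute
continuity has not been proved before for any open set of negatively curved
metrics. We do not settle the question for arbitrary negatively curved metrics,
and the size of our neighborhood, which depends on the manifold, is not explicit.

The result is stated in Section~2. There we also show that, at an energy where
the IDS is not Lipschitz, there exists a slowly growing solution of the
Schr\"odinger equation whose translates by $\Gamma$ exchange no flux with
infinity. In Section~3 we find, with the help of the virial identity, a place
where such a solution looks like a spherical wave with a distant center. This wave
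and its translate by a suitable element of $\Gamma$ have different fronts, and
therefore their mutual flux cannot vanish. For bounded energies this is verified
in Section~4 by a passage to the hyperbolic space; the bottom of its spectrum
needs a separate argument. High energies are treated in Section~5, where the two
waves are followed over a distance logarithmic in the energy.

Several ingredients have predecessors. That the singular spectrum carries no
current is a classical principle; in the setting of von Neumann algebras it was
used in \cite{CS}. The virial identity is that of \cite{Xa, DG}. The comparison of
phases coming from different directions resembles the argument of \cite{ASW} for
trees. Finally, the geometric fact behind Section~5 is the non-integrability of
the horospherical foliations, which is exploited in \cite{Dol}.

\section{The density of states and standing waves}

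{\bf 1.}
Let $(M,g_0)$ be a closed connected manifold of dimension $n+1\geq2$ and of
constant curvature $-1$, so that $M=\Gamma\backslash X$, where $(X,g_0)$ is the
hyperbolic space. We consider a smooth metric $g$ and a smooth real function $V$
on $M$ such that
\begin{equation}
\|g-g_0\|_{C^3(M)}+\|V\|_{C^1(M)}\leq\ep,
\label{eq:small}\end{equation}
lift them to $X$ and set $H=-\Delta_g+V$ in the space $L_2(X)$. Distances
$d(x,y)$, geodesic segments $[x,y]$, gradients and integrals refer to the metric
$g$. We always suppose that $\ep\in(0,1)$ is so small that $g_0/2\leq g\leq2g_0$
and the sectional curvature of $g$ lies in $[-1.1^2,-0.9^2]$. Unless stated
otherwise, positive constants $C$, $c$ depend on $(M,g_0)$ only. We fix a point
$o$ and a bounded fundamental polyhedron $F\ni o$, and write $|x|=d(o,x)$,
$(\gamma u)(x)=u(\gamma^{-1}x)$.

\begin{theorem}\label{main}
There exist $\ep>0$ and $s>0$, depending on $(M,g_0)$ only, such that under
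assumption \e{eq:small} the spectrum of $H$ is purely a.c. In particular, $H$ has
no eigenvalues. Moreover, for every $\lambda_*$ and all Borel sets
$\Lambda\subset(-\infty,\lambda_*]$,
\[
\N(\Lambda)+\|(1+|x|)^{-s}E(\Lambda)\|^2\leq C(H,\lambda_*)\,|\Lambda|,
\]
where $|\Lambda|$ is the Lebesgue measure of $\Lambda$.
\end{theorem}

We shall often use two consequences of integration by parts. Let $\psi>0$ be a
weight with $|\nabla\psi|\leq C\psi$, and let $u$ be a smooth real function with
$\int\psi u^2<\infty$. Summing the local Caccioppoli inequalities, we have
\begin{equation}
\int\psi|\nabla u|^2\leq C\int\psi\bigl((1+|\lambda|)u^2+|(H-\lambda)u|^2\bigr).
\label{eq:Cac}\end{equation}
If $Hu=\lambda u$, then multiplication of this equation by $\psi u$ gives also
\begin{equation}
(\lambda-C)\int\psi u^2\leq2\int\psi|\nabla u|^2.
\label{eq:Cac1}\end{equation}

\medskip

{\bf 2.}
Set $\ell(\gamma)=1+d_{g_0}(o,\gamma o)$. By a theorem of P.~Jolissaint
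\cite{Jol}, the group $\Gamma$ has the rapid decay property: there exists $s>0$
such that $\|f*h\|\leq C\|\ell^sf\|\,\|h\|$, where the norms are taken in
$\ell_2(\Gamma)$. This number $s$ is fixed from now on. The inversion
$\gamma\mapsto\gamma^{-1}$ allows us to interchange the roles of $f$ and $h$. Since
$\ell(\gamma_1\gamma_2)^s\leq2^s(\ell(\gamma_1)^s+\ell(\gamma_2)^s)$, it follows,
as was observed in \cite{Laf}, that
\begin{equation}
\|\ell^s(f*h)\|\leq C\|\ell^sf\|\,\|\ell^sh\|.
\label{eq:RD}\end{equation}

\begin{lemma}\label{temp}
For every bounded Borel set $\Lambda$,
\[
\|(1+|x|)^{-s}E(\Lambda)\|^2\leq C\N(\Lambda).
\]
\end{lemma}

Indeed, let $P=E(\Lambda)$ and $w=\sum_\gamma\ell(\gamma)^{-s}1_{\gamma F}$. The
function $w$ is comparable to $(1+|x|)^{-s}$. Set $a=\|wP\|^2=\|wPw\|$ and
$h(\gamma)=\|1_{\gamma F}P1_F\|$. Denoting by $\|\cdot\|_2$ the Hilbert--Schmidt
norm, we have
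\[
\|\ell^{-s}h\|^2\leq\|wP1_F\|_2^2\leq\|wP\|^2\|P1_F\|_2^2=a\N(\Lambda).
\]
For a unit vector $f\in L_2(X)$, put $\phi(\gamma)=\|1_{\gamma F}wf\|$ and
$\check\phi(\gamma)=\phi(\gamma^{-1})$, so that $\|\ell^s\phi\|=1$. Since $P$
commutes with $\Gamma$, estimate \e{eq:RD} yields
\[
(Pwf,wf)\leq\sum_{\gamma_1,\gamma_2}h(\gamma_1^{-1}\gamma_2)\phi(\gamma_1)\phi(\gamma_2)
=\sum_\gamma h(\gamma)(\check\phi*\phi)(\gamma)\leq C\sqrt{a\N(\Lambda)}.
\]
Thus $a\leq C\sqrt{a\N(\Lambda)}$, which proves the lemma.

\medskip

{\bf 3.}
A real solution of the equation $Hu=\lambda u$ will be called \emph{tempered} if
$(1+|x|)^{-s}u\in L_2(X)$. By a \emph{multiplier} we mean a bounded real Lipschitz
function $\chi$ whose gradient decays exponentially as $|x|\to\infty$. The class of
multipliers is $\Gamma$-invariant and does not depend on $g$. The flux of a pair of
functions is defined by the formula
\[
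\omega_\chi(u,v)=\int\langle\nabla\chi,\,u\nabla v-v\nabla u\rangle\,dx.
\]
For tempered solutions this integral converges in view of \e{eq:Cac}. If $u$ and
$v$ solve the same equation, then the field $u\nabla v-v\nabla u$ has zero
divergence. Hence, whenever the integral converges absolutely,
\begin{equation}
\omega_\chi(u,v)=\lim_{r\to\infty}\int_{S_r}\chi\,(u\,\partial_rv-v\,\partial_ru),
\label{eq:flux}\end{equation}
where $S_r$ are the spheres with any fixed center. We say that a tempered solution
$u\not\equiv0$ is a \emph{standing wave} of energy $\lambda$ if
\begin{equation}
\omega_\chi(\gamma_1u,\gamma_2u)=0
\quad\text{for all multipliers }\chi\text{ and all }\gamma_1,\gamma_2\in\Gamma.
\label{eq:stand}\end{equation}
Finally, a point $\lambda$ is called \emph{irregular} if there are intervals
$\Lambda_j$, with both endpoints tending to $\lambda$, such that
$\N(\Lambda_j)/|\Lambda_j|\to\infty$. Irregular points belong to the spectrum of
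$H$ and hence to $[-1,\infty)$.

\begin{proposition}\label{wave}
If $\lambda$ is irregular, then there exists a standing wave $u$ of energy
$\lambda$ such that
\begin{equation}
\|(1+|x|)^{-s}u\|\leq C,\qquad\sup_F|u|\geq1.
\label{eq:norm}\end{equation}
\end{proposition}

To prove this, let $\lambda_j$ be the midpoint of $\Lambda_j$, and let $e_j(x,y)$
be the integral kernel of $E(\Lambda_j)$. It is smooth and real, and
$\|e_j(\cdot,y)\|^2=e_j(y,y)$. By \e{eq:IDS} there is a point $y_j\in F$ with
$e_j(y_j,y_j)\geq c\N(\Lambda_j)$. The function
$u_j=e_j(\cdot,y_j)/e_j(y_j,y_j)$ lies in the range of $E(\Lambda_j)$ and satisfies
\[
u_j(y_j)=1,\qquad\|u_j\|^2\leq C/\N(\Lambda_j).
\]
Therefore Lemma~\ref{temp} shows that
\begin{equation}
\|(1+|x|)^{-s}(H-\lambda_j)^mu_j\|\leq C|\Lambda_j|^m,\quad m=0,1,\ldots
\label{eq:uj}\end{equation}
By elliptic regularity, a subsequence of $u_j$ converges in $C^1_{loc}$ to a
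solution of $Hu=\lambda u$ obeying \e{eq:norm}. For $f,h$ in the domain of $H$, we
have
\[
\omega_\chi(f,h)=\int\chi\,\bigl(f\,(H-\lambda_j)h-h\,(H-\lambda_j)f\bigr),
\]
whence
\[
|\omega_\chi(\gamma_1u_j,\gamma_2u_j)|\leq\sup|\chi|\,|\Lambda_j|\,\|u_j\|^2
\leq C\sup|\chi|\,|\Lambda_j|/\N(\Lambda_j)\to0.
\]
Estimates \e{eq:uj}, \e{eq:Cac} and the exponential decay of $\nabla\chi$ allow us
to pass to the limit in the left-hand side. This gives \e{eq:stand}.

If there are no irregular points, then by compactness
$\N(\Lambda)\leq C(H,\lambda_*)|\Lambda|$ for all intervals, and hence for all Borel
sets, in $(-\infty,\lambda_*]$. Together with Lemma~\ref{temp} this implies all
assertions of Theorem~\ref{main}. Thus it remains to exclude irregular points.

\section{The virial identity and almost spherical waves}

{\bf 1.}
For a point $p\in X$, we set $r=d(p,\cdot)$, $\nu=\nabla r$ and $U=\nabla\nu$. Let
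$\Pi$ be the orthogonal projection onto $\nu^\perp$, let $\nabla^\perp=\Pi\nabla$,
and let
\[
W=U-(\coth r)\,\Pi,\qquad\mu=\tr W=\Delta r-n\coth r.
\]
We need to know that the spheres of the metric $g$ are close to the hyperbolic ones
uniformly in the radius.

\begin{lemma}\label{geom}
If $\ep$ is small enough, then for all $p$ and all $r>0$
\[
|W|\leq C\ep\tanh r,\qquad|\nabla W|\leq C\ep,\qquad
|\partial_r^2\mu|\leq C\ep\coth r.
\]
\end{lemma}

Indeed, let $\mathsf R$ be the curvature tensor of $g$, and let $\mathsf R^\circ$ be
its difference with the tensor of constant curvature $-1$ built from $g$. By
\e{eq:small}, $|\mathsf R^\circ|+|\nabla\mathsf R^\circ|\leq C\ep$. The Riccati
equation for $U$ can be written as
\begin{equation}
\nabla_\nu W+2(\coth r)\,W+W^2+\mathsf R^\circ(\cdot,\nu)\nu=0.
\label{eq:Ric}\end{equation}
Near $p$ the tensor $r^{-1}W$ is a smooth function of the polar coordinates. So long
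as $|W|^2\leq\ep$, equation \e{eq:Ric} implies that
$\partial_r(|W|\sinh^2r)\leq C\ep\sinh^2r$, whence $|W|\leq C\ep\tanh r$. By
continuity this bound persists for all $r$. Now \e{eq:Ric} and its radial derivative
give $|\nabla_\nu W|\leq C\ep$ and $|\nabla^2_\nu W|\leq C\ep\coth r$. Let $Y$ be an
angular coordinate field. Then $\nabla_\nu Y=\nabla_Y\nu=UY$, so that
$\partial_r|Y|\geq\frac12(\coth r)|Y|$. Applying $\nabla_Y$ to \e{eq:Ric} and using
that $[\nabla_\nu,\nabla_Y]W=[\mathsf R(\nu,Y),W]$, we find
\[
\partial_r|\nabla_YW|\leq-(2\coth r-C\ep)|\nabla_YW|+C\ep(\coth r)|Y|
\leq C\ep\,\partial_r|Y|.
\]
Since $\nabla_YW$ vanishes at $r=0$, this yields $|\nabla_YW|\leq C\ep|Y|$.

\medskip

{\bf 2.}
Let $Hu=\lambda u$, and let $Z$ be a smooth vector field which has compact support
or, for tempered $u$, decays exponentially together with $\nabla Z$ and
$\nabla\dv Z$. Multiplying the equation by $2Zu+(\dv Z)u$ and integrating by parts,
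we obtain the virial identity
\begin{equation}
2\int\langle\nabla_{\nabla u}Z,\nabla u\rangle
=\int(ZV)u^2-\int u\,\langle\nabla\dv Z,\nabla u\rangle.
\label{eq:vir}\end{equation}
It does not contain $\lambda$. Let us apply it to the polar coordinates with center
$o$. We use the weights
\[
e_\delta=(\cosh r)^{-\delta},\quad0<\delta<1,\qquad\sigma=(\cosh r)^{-2}.
\]

\begin{proposition}\label{radial}
Let $u\not\equiv0$ be a tempered solution of $Hu=\lambda u$. The inequality
\begin{equation}
\int e_\delta\bigl(|\nabla^\perp u|^2+\sigma u^2\bigr)\leq\eta\int e_\delta u^2
\label{eq:rad}\end{equation}
holds for all sufficiently small $\delta$ in each of the following cases:

$(i)$ $\lambda\geq C_1$ and $\eta=C_1\ep$, where $C_1$ depends on $(M,g_0)$ only;

$(ii)$ $g=g_0$, $V=0$, and $\eta>0$ is arbitrary.
\end{proposition}

For the proof, we take $Z=\phi(r)\nu$ with $\phi=e_\delta\tanh r$. Then
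$\phi'=e_\delta(\sigma-\delta\tanh^2r)$ and $\phi U\geq\frac12e_\delta\Pi$, so that
\[
2\langle\nabla_{\nabla u}Z,\nabla u\rangle\geq
\tfrac12e_\delta\bigl(|\nabla^\perp u|^2+\sigma|\nabla u|^2\bigr)
-2\delta e_\delta|\nabla u|^2.
\]
Further, $\dv Z=\phi'+ne_\delta+\phi\mu$, and hence
\[
\nabla\dv Z=\phi(\partial_r\mu)\,\nu+\phi\nabla^\perp\mu+O\bigl((\sigma+\delta)e_\delta\bigr).
\]
The second term here contributes to \e{eq:vir} at most
$C\ep\int e_\delta|u||\nabla^\perp u|$. In the contribution of the first term we
integrate by parts once more and use Lemma~\ref{geom}:
\[
\Bigl|\int\phi(\partial_r\mu)\,u\,\partial_ru\Bigr|
=\frac12\Bigl|\int\bigl((\partial_r\mu)\dv Z+\phi\,\partial_r^2\mu\bigr)u^2\Bigr|
\leq C\ep\int e_\delta u^2.
\]
By the Cauchy--Schwarz inequality and \e{eq:Cac}, it follows that
\begin{equation}
\int e_\delta\bigl(|\nabla^\perp u|^2+\sigma|\nabla u|^2\bigr)
\leq C\int e_\delta\bigl(\ep+\sigma+\delta(1+|\lambda|)\bigr)u^2.
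\label{eq:vir1}\end{equation}
If $\lambda$ is large, then, by \e{eq:Cac1} with $\psi=e_\delta\sigma$, the term with
$\sigma$ on the right is absorbed by the left-hand side. This gives $(i)$ for
$\delta\leq\ep/\lambda$. In case $(ii)$ estimate \e{eq:vir1} holds with $\ep=0$. The
integral of $e_\delta\sigma u^2$ stays bounded as $\delta\to0$, whereas that of
$e_\delta u^2$ tends to infinity, because the Laplacian on the hyperbolic space has no
eigenvalues. This gives $(ii)$.

\medskip

{\bf 3.}
Inequality \e{eq:rad} says that $u$ is almost radial on average. We now pick a
single place where this is true and move it to the origin. Set $\beta=1/100$ and
\[
K_p(x)=\exp\bigl(-\beta|x|-(2n+1)\,d(o,[p,x])\bigr).
\]
This weight decays only slowly in the shadow that a ball around $o$ casts from the
point $p$. By convexity of the distance function, $d(o,[p,x])$ is $1$-Lipschitz in
$x$, so that \e{eq:Cac} applies to $\psi=K_p$. Let $L-1$ be a bound, independent of
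$g$, for the diameter of $F$.

\begin{lemma}\label{select}
Suppose that a tempered solution $u\not\equiv0$ satisfies \e{eq:rad} for some
$\delta\leq\beta/2$. Then there exist a constant multiple $v$ of a $\Gamma$-translate
of $u$ and a point $p$ such that $e^{-2|p|}\leq C\eta$ and
\begin{equation}
\int_{|x|\leq L}v^2\geq1,\qquad
\int K_p\,\bigl(v^2+\eta^{-1}|\nabla^\perp v|^2\bigr)\leq C,
\label{eq:good}\end{equation}
where $\nabla^\perp$ now refers to the center $p$.
\end{lemma}

Indeed, let $K(z,x)=\exp\bigl(-\beta d(z,x)-(2n+1)d(z,[o,x])\bigr)$. Denote by
$x_0=x,x_1,\ldots$ the points of $[o,x]$ with $d(x,x_i)=i$. Since
$e_\delta(z)\leq e^{\beta d(z,x)/2}e_\delta(x)$ and balls of radius $\rho$ have volume
at most $Ce^{1.1n\rho}$, we have
\[
\int K(z,x)e_\delta(z)\,dz\leq Ce_\delta(x)\sum_ie^{-\beta i/2}\int e^{-2n\,d(z,x_i)}dz
\leq Ce_\delta(x).
\]
Let $I(z)$ be the integral of $u^2$ over the unit ball centered at $z$, and let
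\[
I_1(z)=\int K(z,x)\bigl(u^2+\eta^{-1}|\nabla^\perp u|^2\bigr)dx+\eta^{-1}\sigma(z)I(z).
\]
By the Fubini theorem and \e{eq:rad},
$\int e_\delta I_1\leq C\int e_\delta u^2\leq C\int e_\delta I$. Therefore there is a
point $z$ where $I(z)>0$ and $I_1(z)\leq CI(z)$. It remains to choose $\gamma$ with
$\gamma z\in\overline F$ and to set $v=I(z)^{-1/2}\gamma u$, $p=\gamma o$.

\section{Bounded energies}

{\bf 1.}
We start with the unperturbed operator.

\begin{theorem}\label{free}
If $g=g_0$ and $V=0$, then there are no standing waves of any energy.
\end{theorem}

Suppose that $u$ is a standing wave. For $\psi=e^{-\delta|x|}$, we have
\[
\frac{n^2}4\int\psi^2u^2\leq\int|\nabla(\psi u)|^2=(\lambda+\delta^2)\int\psi^2u^2.
\]
Since $\delta>0$ is arbitrary, $\lambda=n^2/4+\kappa^2$ with $\kappa\geq0$.

Let us use Proposition~\ref{radial}$(ii)$ and Lemma~\ref{select} with
$\eta=\eta_j\to0$. We obtain solutions $v_j$ and points $p_j$ with
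$|p_j|\to\infty$. By \e{eq:good} we may assume that $p_j$ tends to a point $\xi$ of
the sphere at infinity and that $v_j$ tends in $C^1_{loc}$ to a solution
$v\not\equiv0$ which is constant on the horospheres centered at $\xi$. Let $b$ be the
corresponding Busemann function, so that $|\nabla b|=1$ and $\Delta b=n$. Then
\[
v=e^{-nb/2}y(b),\qquad y''+\kappa^2y=0.
\]
The group $\Gamma$ has no fixed point at infinity. We choose $\gamma$ with
$\tilde\xi:=\gamma\xi\neq\xi$ and set $\tilde v=\gamma v$, $\tilde b=\gamma b$.

Outside of any neighborhood of $\xi$ in the compactification of $X$, the distances
$d(o,[p_j,x])$ are bounded uniformly for large $j$. So, by \e{eq:good} and
\e{eq:Cac}, the integrals of $e^{-\beta|x|}(v_j^2+|\nabla v_j|^2)$ over the complement
of such a neighborhood are bounded. This allows us to pass to the limit in
\e{eq:stand} for multipliers with $\nabla\chi=O(e^{-|x|})$. For them we get
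\begin{align}
\omega_\chi(v,\tilde v)&=0\quad\text{if }\chi=0\text{ near }\xi\text{ and }\tilde\xi,
\label{eq:f1}\\
\omega_\chi(v,u)&=0\quad\text{if }\chi=0\text{ near }\xi,\qquad
\omega_\chi(\tilde v,u)=0\quad\text{if }\chi=0\text{ near }\tilde\xi.
\label{eq:f2}
\end{align}

In the polar coordinates $(r,\theta)$, $\theta\in\mathbb S^n$, with an arbitrary
center $x_0$, we have
\begin{equation}
e^{b-r}=\mathrm{const}\cdot\bigl(1-\langle\theta,\xi\rangle
+e^{-2r}(1+\langle\theta,\xi\rangle)\bigr),
\label{eq:Bus}\end{equation}
and similarly for $\tilde b$. Note also that $\mathcal I=(y')^2+\kappa^2y^2$ is a
constant and
\[
y(t)y'(\tilde t)-y'(t)y(\tilde t)=\mathcal I\,S(t-\tilde t),
\]
where $S(t)=\kappa^{-1}\sin\kappa t$ for $\kappa>0$ and $S(t)=t$ for $\kappa=0$. Thus,
as $r\to\infty$,
\[
v\,\partial_r\tilde v-\tilde v\,\partial_rv
=e^{-n(b+\tilde b)/2}\bigl(\mathcal I\,S(b-\tilde b)+o(1)\bigr)
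\]
locally uniformly in $\theta\neq\xi,\tilde\xi$. Let us apply \e{eq:f1} and
\e{eq:flux} to multipliers which, for $r\geq1$, are smooth functions of $\theta$
only. By \e{eq:Bus} the function $e^{-n(b+\tilde b)/2}\sinh^nr$ has a positive limit.
Therefore $\mathcal I\,S(\Phi(\theta))=0$ for all $\theta\neq\xi,\tilde\xi$, where
\[
\Phi(\theta)=\lim_{r\to\infty}(b-\tilde b)
=\ln\frac{1-\langle\theta,\xi\rangle}{1-\langle\theta,\tilde\xi\rangle}+\mathrm{const}.
\]
The function $\Phi$ takes all real values, and hence $\mathcal I=0$. Since
$v\not\equiv0$, this is possible only if $\kappa=0$ and $y$ is a constant. We may
suppose that $y=1$.

\medskip

{\bf 2.}
In this remaining case $\lambda=n^2/4$, and we use relations \e{eq:f2}. The radial
equation $G''+n(\coth r)G'+\lambda G=0$ has a solution $G(r)$ such that
$e^{nr/2}G(r)$ is an analytic function of $e^{-2r}$ equal to $1$ at $r=\infty$. The
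regular solution $\varphi_0$, normalized by $\varphi_0(0)=1$, is comparable to
$(1+r)e^{-nr/2}$, so that $G$ and $\varphi_0$ are linearly independent. The mean value
of $u$ over the sphere $S_r$ centered at $x_0$ is $u(x_0)\varphi_0(r)$. Consequently,
\begin{equation}
\int_{S_r}(G\,\partial_ru-u\,G')=c_0u(x_0),\qquad c_0\neq0,
\label{eq:Green}\end{equation}
for all $r>0$.

Let $\zeta+\tilde\zeta=1$ be a smooth partition of unity on $\mathbb S^n$ such that
$\zeta=0$ near $\xi$ and $\tilde\zeta=0$ near $\tilde\xi$. For $r\geq1$, we set
$\chi=\zeta G/v$ and $\tilde\chi=\tilde\zeta G/\tilde v$, and we extend these
functions smoothly to the unit ball. By \e{eq:Bus} they are smooth functions of
$\theta$ and $e^{-2r}$ up to $r=\infty$. Thus they are multipliers with gradients
$O(e^{-r})$. We have
\[
\chi\,(v\,\partial_ru-u\,\partial_rv)=\zeta\,(G\,\partial_ru-u\,G')+uv\,\partial_r\chi.
\]
The integral of the last term over $S_r$ is $O(e^{-r}\|u\|_{L_2(S_r)})$, and it tends
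to zero along a sequence of radii because $u$ is tempered. The same is true for
$\tilde\chi$ and $\tilde v$. Adding the two relations \e{eq:f2} and using
\e{eq:flux}, \e{eq:Green}, we find that $u(x_0)=0$. Since $x_0$ is arbitrary,
$u\equiv0$. This proves Theorem~\ref{free}.

\begin{corollary}\label{bounded}
For every $\lambda_1$ there exists $\ep>0$ such that, under assumption \e{eq:small},
the operator $H$ has no irregular points $\lambda\leq\lambda_1$.
\end{corollary}

Indeed, otherwise there are $g_j\to g_0$ in $C^3$, $V_j\to0$ in $C^1$ and irregular
points $\lambda_j\in[-1,\lambda_1]$ of the corresponding operators. By
Proposition~\ref{wave}, there are standing waves $u_j$ obeying \e{eq:norm} with a
common constant. By interior $W^{2,q}$-estimates, a subsequence converges in
$C^1_{loc}$ to a tempered solution $u\not\equiv0$ of the unperturbed equation.
Relations \e{eq:stand} pass to the limit in view of \e{eq:norm} and \e{eq:Cac}. This
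contradicts Theorem~\ref{free}.

\section{High energies}

Our goal here is to prove the following result.

\begin{theorem}\label{high}
There exist $\ep>0$ and $\lambda_1$ such that, under assumption \e{eq:small}, there
are no standing waves of energy $\lambda\geq\lambda_1$.
\end{theorem}

Suppose that a standing wave of a large energy $\lambda=k^2$ exists. By
Proposition~\ref{radial}$(i)$ and Lemma~\ref{select}, there are a standing wave $v$
and a point $p$ such that $e^{-2|p|}\leq C\ep$ and \e{eq:good} holds with
$\eta=C_1\ep\leq1$. In subs.~1 we describe $v$ in the shadow of a ball around $o$. In
subs.~2 we compare two families of fronts, and in subs.~3 we compute the flux.

\medskip

{\bf 1.}
Below $r$, $\nu$, $U$ and $W$ refer to the center $p$. Let $\Sigma$ be the sphere with
this center passing through $o$, and let $\Theta_R$ be the ball in $\Sigma$ of radius
$R$ centered at $o$. We use the coordinates $t=r-|p|$ and $\theta\in\Sigma$, the
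radial projection of a point. Then $dx=J\,dt\,d\theta$, where $d\theta$ is the area
element of $\Sigma$, $J=1$ for $t=0$, and $\partial_t\ln J=\Delta r$. Angular
coordinate fields grow at least as $e^{0.9t}$. Integrating the bound
$|\nabla\mu|\leq C\ep$ along the rays, we therefore see that
\begin{equation}
|\nabla^\perp\ln J|\leq C\ep,\qquad|\nabla f|\leq Ce^{-0.9t}|\nabla_\Sigma f|
\quad\text{for }f=f(\theta).
\label{eq:J}\end{equation}
This holds for $t$ bounded from below by any fixed number (on which $C$ depends),
provided $\ep$ is small enough, so that $|p|$ is large. For the same reason, the points
$x$ with $d(o,[p,x])$ bounded by a fixed number project into a ball $\Theta_R$ of a
fixed radius. We only consider $R$ so large that the ball $|x|\leq L$ lies in
$[-L,L]\times\Theta_R$.

\begin{lemma}\label{WKB}
For a fixed $R$, small $\ep$ and large $k$, there exists $a\in\mathbb C$ such that
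$C_R^{-1}\leq|a|\leq C_R$ and, for all $\tau\in[0,5\ln k]$,
\[
\int_{[\tau,\tau+1]\times\Theta_R}
\bigl|v-ik^{-1}\partial_rv-ae^{ikr}J^{-1/2}\bigr|^2dx\leq C_R(\ep+k^{-1/2}).
\]
\end{lemma}

In the proof all constants may depend on $R$. By \e{eq:good} and \e{eq:Cac}, on the
set $Q=[-L-1,5\ln k+L+1]\times\Theta_{2R}$ we have
\begin{equation}
\int_Q\bigl(v^2+|\nabla^\perp v|^2+k^{-2}|\nabla v|^2\bigr)dx\leq Ck^{1/20}.
\label{eq:Q}\end{equation}
The areas of $\Theta_R$ and $\Theta_{2R}$ are bounded from above and from below. So
there is a smooth function $f(\theta)\geq0$, supported in $\Theta_{2R}$, such that
$\int f\,d\theta=1$, $f\geq c$ on $\Theta_R$ and $f+|\nabla_\Sigma f|\leq C$. We also
fix a smooth function $\psi_0(t)\geq0$ with integral $1$ which is supported in
$[-L-1,L+1]$ and is positive on $[-L,L]$, and put $\psi_\tau(t)=\psi_0(t-\tau)$.

Set $w=J^{1/2}v$ and $A=e^{-ikr}(w-ik^{-1}\partial_tw)$. If $\Delta^\perp$ denotes the
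Laplacian on the spheres $t=\mathrm{const}$, then the equation $Hv=k^2v$ reads as
\[
\partial_tA=-ik^{-1}e^{-ikr}\bigl(qw-J^{1/2}\Delta^\perp v\bigr),\qquad
q=V+\tfrac12\partial_r\Delta r+\tfrac14(\Delta r)^2,
\]
where $q$ is bounded on $Q$. Since
\[
\int fJ^{1/2}\Delta^\perp v\,d\theta
=-\int\langle\nabla^\perp(fJ^{-1/2}),\nabla^\perp v\rangle J\,d\theta,
\]
estimates \e{eq:J} and \e{eq:Q} show that the total variation of the function
$t\mapsto\int Af\,d\theta$ does not exceed $Ck^{-1+1/40}(\ln k)^{1/2}$. Thus, for some
number $a$,
\begin{equation}
\int Af\,d\theta=a+O(k^{-1/2}),\qquad-L-1\leq t\leq5\ln k+L+1.
\label{eq:mean}\end{equation}

Next, we check that the mean value of $|A|^2$ is also almost conserved. Multiplying
the equation by $f\psi_\tau v$ and using \e{eq:Q}, we find that
\[
\int f\psi_\tau\bigl(k^{-2}(\partial_rv)^2-v^2\bigr)dx=O(k^{-1/2}).
\]
Let us apply \e{eq:vir} to the field $Z=f(\theta)\phi(t)\nu$, where $\phi$ has compact
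support and $\phi'=\psi_0-\psi_\tau$. By Lemma~\ref{geom}, the gradient of
$\dv Z=f(\phi'+\phi\Delta r)$ is bounded. Moreover,
$\langle\nabla_{\nabla v}Z,\nabla v\rangle
=f\phi'(\partial_rv)^2+O(|\nabla^\perp v||\nabla v|)$. Therefore \e{eq:Q} gives
\[
k^{-2}\int f(\psi_0-\psi_\tau)(\partial_rv)^2dx=O(k^{-1/2}).
\]
Since $e^{ikr}J^{-1/2}A=v-ik^{-1}\partial_rv+O(k^{-1}|v|)$, the last two relations
imply that
\begin{equation}
\iint f\psi_\tau|A|^2dt\,d\theta=2\iint f\psi_0w^2dt\,d\theta+O(k^{-1/2}).
\label{eq:sq}\end{equation}
By \e{eq:good}, the integral on the right is bounded from above and from below by
positive constants.

Finally, the curvature of $\Sigma$ is bounded by the Gauss equation, so that the
Poincar\'e inequality holds on $\Theta_{2R}$ with a uniform constant \cite{Bu}. Set
$\bar w(t)=\int wf\,d\theta$. It follows from \e{eq:good} and \e{eq:J} that
\[
\iint f\psi_0(w-\bar w)^2dt\,d\theta
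\leq C\int_{-L-1}^{L+1}\int_{\Theta_{2R}}|\nabla_\Sigma w|^2d\theta\,dt\leq C\ep.
\]
On the other hand, $\bar w=\Re(ae^{ikr})+O(k^{-1/2})$ according to \e{eq:mean}, and
$2\int\psi_0(\Re ae^{ikr})^2dt=|a|^2(1+O(k^{-1}))$. We conclude that
$c\leq|a|\leq C$ and that the right-hand side of \e{eq:sq} equals
$|a|^2+O(\ep+k^{-1/2})$. Using \e{eq:mean} once more, we obtain
\[
\iint f\psi_\tau|A-a|^2dt\,d\theta=O(\ep+k^{-1/2}).
\]
This proves the lemma, because $f\psi_\tau\geq c$ on $[\tau,\tau+1]\times\Theta_R$.

\medskip

{\bf 2.}
For $\gamma\in\Gamma$, we mark the objects transported by $\gamma$ with a tilde. Thus
$\tilde p=\gamma p$, $\tilde r=d(\tilde p,\cdot)$, $\tilde\nu=\nabla\tilde r$,
$\tilde J=\gamma J$, and so on.

\begin{lemma}\label{fronts}
If $\ep$ is small enough, then there exist $\gamma\in\Gamma$ with $|\gamma o|\leq C$,
a number $t_1$ with $|t_1|\leq C$ and a Lipschitz function $\varphi\geq0$ on $\Sigma$
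with $\varphi+|\nabla_\Sigma\varphi|\leq C$ which have the following properties. On
the cone $\mathcal C=[t_1,\infty)\times\operatorname{supp}\varphi$,
\begin{equation}
d(o,[p,x])+d(o,[\tilde p,x])+|r-\tilde r|+|\ln(J/\tilde J)|\leq C,\qquad
|\nu-\tilde\nu|\leq Ce^{-0.9t}.
\label{eq:cone}\end{equation}
Moreover, for all $t\geq t_1$ and $k\geq C$,
\begin{equation}
\int\varphi(\theta)\sin^2\bigl(k(r-\tilde r)(t,\theta)\bigr)\,d\theta\geq c.
\label{eq:sin}\end{equation}
\end{lemma}

Let us first choose $\gamma$. Every point at infinity is moved by some element of
$\Gamma$. By compactness, there is a finite subset of $\Gamma$ such that, for every
sufficiently distant $p$ and some $\gamma$ from this subset, the $g_0$-geodesic
joining $p$ to $\gamma p$ meets a fixed ball. By the stability of quasi-geodesics (see
\cite{BH}), the same is true for the metric $g$. So the segment $[p,\tilde p]$
contains a point $x_0$ with $|x_0|\leq C$.

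Let $\alpha>0$ be a small constant, to be fixed below; $\ep$ will be small compared to
it. The angle $\vartheta$ between $\nu$ and $\tilde\nu$ equals $\pi$ at $x_0$. By
comparison with constant curvature $-0.9^2$, this angle tends to zero, uniformly, with
the growth of the distance from $[p,\tilde p]$. Hence on a perpendicular to
$[p,\tilde p]$ at $x_0$ there is a point $x_1$ with $|x_1|\leq C(\alpha)$ where
$\vartheta=\alpha$. Let $t_1=t(x_1)$. The sphere $t=t_1$ has bounded second fundamental
form, so that near $x_1$ it is a graph with bounded $C^2$-norm. We choose coordinates
$\theta_1,\ldots,\theta_n$ on this graph so that $Y=\partial/\partial\theta_1$ is, at
$x_1$, the unit vector directed along $\Pi\tilde\nu$. Then, on a coordinate cube
$\mathcal B$ with side $c\alpha$ centered at $x_1$,
\[
\vartheta\leq2\alpha,\qquad|Y|\leq2,\qquad
\alpha/2\leq Y\tilde r\leq2\alpha.
\]
We also have $e^{-2r}+e^{-2\tilde r}\leq\alpha$ on $\mathcal B$ if $\ep$ is small.

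Let us follow the rays issuing from $\mathcal B$, writing $\tau=t-t_1\geq0$. In this
paragraph the constants do not depend on $\alpha$. Since
$\partial_t\cos\vartheta=\langle\tilde U\nu,\nu\rangle\geq0.9\sin^2\vartheta$, the
function $e^{0.9\tau}\tan(\vartheta/2)$ does not increase. Thus
\[
|\nu-\tilde\nu|\leq3\alpha e^{-0.9\tau},\qquad
|\coth r-\coth\tilde r|\leq C\alpha e^{-\tau}.
\]
By Lemma~\ref{geom},
$\nabla_\nu\tilde W=\nabla_{\tilde\nu}\tilde W+O(\ep|\nu-\tilde\nu|)$. Subtracting
equations \e{eq:Ric} for $W$ and $\tilde W$, we therefore get
\[
\partial_t|W-\tilde W|\leq-|W-\tilde W|+C\ep e^{-0.9\tau}.
\]
It follows that $|W-\tilde W|\leq C\ep e^{-0.9\tau}$, and hence
\begin{equation}
|U-\tilde U|\leq C(\alpha+\ep)e^{-0.9\tau}.
\label{eq:UU}\end{equation}
We extend $Y$ as an angular coordinate field. Then $\nabla_\nu Y=UY$ and
$|Y|\leq2e^{1.1\tau}$. Using the equalities $U\nu=\tilde U\tilde\nu=0$, we find that
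\[
\partial_t(Y\tilde r)=\langle\tilde U\nu,Y\rangle+\langle\tilde\nu,UY\rangle
=\langle(U-\tilde U)(\tilde\nu-\nu),Y\rangle
=O\bigl(\alpha(\alpha+\ep)e^{-0.7\tau}\bigr).
\]
Now we fix $\alpha$ so small that, for $\ep\leq\alpha$, this implies
\begin{equation}
\alpha/4\leq\partial\tilde r/\partial\theta_1\leq3\alpha
\quad\text{on }[t_1,\infty)\times\mathcal B.
\label{eq:mono}\end{equation}

For $\varphi$ we take a cut-off function which is supported in $\mathcal B$ and equals
$1$ on the concentric cube of half the size; it is transferred to $\Sigma$ by the
radial projection, which is bi-Lipschitz with bounded constants. For fixed
$t,\theta_2,\ldots,\theta_n$, the function $r$ is constant, and \e{eq:mono} allows us
to use $\tilde r$ as the variable of integration instead of $\theta_1$. It runs over
an interval of length at least $c$. This gives \e{eq:sin}.

It remains to verify the first estimate \e{eq:cone}. Let $x\in\mathcal C$, and let $x'$
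be the point of $\mathcal B$ on the segment $[p,x]$. The triangle with vertices
$\tilde p$, $x'$, $x$ has an angle at least $\pi-2\alpha$ at $x'$, and hence
$d(x',[\tilde p,x])\leq C$. Since $|x'|\leq C$, both distances in \e{eq:cone} are
bounded. The functions $r-\tilde r$ and $\ln(J/\tilde J)$ are bounded on
$\mathcal B$. Their derivatives in $t$ are $1-\cos\vartheta$ and, by \e{eq:J},
$\tr(U-\tilde U)+O(|\nu-\tilde\nu|)$. According to \e{eq:UU} both derivatives decay
exponentially, which concludes the proof of the lemma.

\medskip

{\bf 3.}
Now we can compute the flux of the pair $v$, $\tilde v=\gamma v$. Let $T=4\ln k$,
$\Psi=k(r-\tilde r)$, and
\[
\chi=\min\{1,(t-T)_+\}\,\varphi(\theta)\sin\Psi,\qquad
\mathcal S=[T,T+1]\times\operatorname{supp}\varphi.
\]
The function $\chi$ is supported in the part $t\geq T$ of the cone $\mathcal C$. By
\e{eq:J} and \e{eq:cone}, it is a multiplier and
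\[
\nabla\chi=1_{\mathcal S}\,\varphi\,(\sin\Psi)\,\nu+O(ke^{-0.9t}).
\]
It follows from \e{eq:good}, \e{eq:Cac} and \e{eq:cone} that
\[
\int_{\mathcal C}e^{-\beta t}\bigl(|v||\nabla\tilde v|+|\tilde v||\nabla v|\bigr)dx\leq Ck.
\]
So the remainder in $\nabla\chi$ contributes to $\omega_\chi(v,\tilde v)$ at most
$Ck^2e^{-0.89T}\leq Ck^{-1}$. With the same accuracy we may replace
$\langle\nu,\nabla\tilde v\rangle$ by $\langle\tilde\nu,\nabla\tilde v\rangle$. Set
$z=v-ik^{-1}\langle\nu,\nabla v\rangle$ and $\tilde z=\gamma z$. Then
\[
v\langle\tilde\nu,\nabla\tilde v\rangle-\tilde v\langle\nu,\nabla v\rangle
=k\Im\bigl(z\overline{\tilde z}\bigr),
\]
so that
\begin{equation}
k^{-1}\omega_\chi(v,\tilde v)
=\int_{\mathcal S}\varphi\,(\sin\Psi)\Im\bigl(z\overline{\tilde z}\bigr)dx+O(k^{-2}).
\label{eq:last}\end{equation}

According to \e{eq:cone}, the sets $\mathcal S$ and $\gamma^{-1}\mathcal S$ lie in
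$[T-C,T+C]\times\Theta_R$, where $C$ and $R$ depend on $(M,g_0)$ only. Therefore
Lemma~\ref{WKB} shows that
\[
z=ae^{ikr}J^{-1/2}+O(\ep^{1/2}+k^{-1/4}),\qquad
\tilde z=ae^{ik\tilde r}\tilde J^{-1/2}+O(\ep^{1/2}+k^{-1/4})
\]
in the space $L_2(\mathcal S)$. The functions $J^{-1/2}$ and $\tilde J^{-1/2}$ are
bounded in this space. Substituting into \e{eq:last} and using \e{eq:cone},
\e{eq:sin}, we obtain
\begin{align*}
k^{-1}\omega_\chi(v,\tilde v)
&=|a|^2\int_T^{T+1}\!\!\int\varphi\,(J/\tilde J)^{1/2}\sin^2\Psi\,d\theta\,dt
+O(\ep^{1/2}+k^{-1/4})\\
&\geq c-C(\ep^{1/2}+k^{-1/4}).
\end{align*}
For small $\ep$ and large $k$ the right-hand side is positive, which contradicts
\e{eq:stand}. This proves Theorem~\ref{high}.

By Proposition~\ref{wave} and Theorem~\ref{high}, there are no irregular points
$\lambda\geq\lambda_1$. By Corollary~\ref{bounded}, after a further decrease of $\ep$
there are no irregular points $\lambda\leq\lambda_1$ either. As was explained at the
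end of Section~2, this completes the proof of Theorem~\ref{main}.

\begin{thebibliography}{99}

\bibitem{ASW} M. Aizenman, R. Sims and S. Warzel, Stability of the absolutely
continuous spectrum of random Schr\"odinger operators on tree graphs, Probab. Theory
Related Fields {\bf 136} (2006), 363--394.

\bibitem{ABS} N. Avni, J. Breuer and B. Simon, Periodic Jacobi matrices on trees,
Adv. Math. {\bf 370} (2020), 107241.

\bibitem{BMP} W. Ballmann, M. Mukherjee and P. Polymerakis, On the spectrum of certain
Hadamard manifolds, SIGMA {\bf 19} (2023), 050.

\bibitem{BCG} G. Besson, G. Courtois and S. Gallot, Entropies et rigidit\'es des
espaces localement sym\'etriques de courbure strictement n\'egative, Geom. Funct.
Anal. {\bf 5} (1995), 731--799.

\bibitem{BH} M. R. Bridson and A. Haefliger, {\em Metric spaces of non-positive
curvature}, Springer, 1999.

\bibitem{Bu} P. Buser, A note on the isoperimetric constant, Ann. Sci. \'Ecole Norm.
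Sup. (4) {\bf 15} (1982), 213--230.

\bibitem{CS} I. Charlesworth and D. Shlyakhtenko, Free entropy dimension and
regularity of non-commutative polynomials, J. Funct. Anal. {\bf 271} (2016),
2274--2292.

\bibitem{Dol} D. Dolgopyat, On decay of correlations in Anosov flows, Ann. of Math.
{\bf 147} (1998), 357--390.

\bibitem{Don} H. Donnelly, Negative curvature and embedded eigenvalues, Math. Z.
{\bf 203} (1990), 301--308.

\bibitem{DG} H. Donnelly and N. Garofalo, Riemannian manifolds whose Laplacians have
purely continuous spectrum, Math. Ann. {\bf 293} (1992), 143--161.

\bibitem{Jol} P. Jolissaint, Rapidly decreasing functions in reduced $C^*$-algebras of
groups, Trans. Amer. Math. Soc. {\bf 317} (1990), 167--196.

\bibitem{Kl} A. Klein, Extended states in the Anderson model on the Bethe lattice,
Adv. Math. {\bf 133} (1998), 163--184.

\bibitem{KOS} T. Kobayashi, K. Ono and T. Sunada, Periodic Schr\"odinger operators on
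a manifold, Forum Math. {\bf 1} (1989), 69--79.

\bibitem{Laf} V. Lafforgue, A proof of property (RD) for cocompact lattices of
$SL(3,\mathbb R)$ and $SL(3,\mathbb C)$, J. Lie Theory {\bf 10} (2000), 255--267.

\bibitem{LL} F. Ledrappier and S. Lim, Local limit theorem in negative curvature, Duke
Math. J. {\bf 170} (2021), 1585--1681.

\bibitem{Th} L. E. Thomas, Time dependent approach to scattering from impurities in a
crystal, Comm. Math. Phys. {\bf 33} (1973), 335--343.

\bibitem{Xa} F. Xavier, Convexity and absolute continuity of the Laplace--Beltrami
operator, Math. Ann. {\bf 282} (1988), 579--585.

\end{thebibliography}

\end{document}
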